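\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\rr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{The De Giorgi threshold for systems with Uhlenbeck structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 35J47, 35J92}
\keywords{Regularity, Uhlenbeck structure, Measurable coefficients}

\begin{document}

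\begin{abstract}
We study whether De Giorgi's theorem holds for vector-valued minimizers of $\int \cc(x)|Du|^{p}\dx$, where $\cc$ is measurable, bounded and bounded away from zero. For $1<p\le 2$ we give the complete answer: it holds if and only if $p\ge 2-2/n$. Below this exponent there are bounded discontinuous minimizers with two components, already in dimension three. We also prove H\"older continuity for $2\le p\le 2(n-1)/(n-2)$, and construct discontinuous minimizers for $4(n-2)/(n-3)<p<n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Scalar regularity theory has two layers. If the coefficients are only measurable, minimizers are H\"older continuous \cite{dg57,lu68,gg82}. If the coefficients are H\"older continuous, so is the gradient. Both statements fail for general vectorial problems \cite{dg68,sy02}. The classical remedy, due to Uhlenbeck \cite{uhl77}, is to let the integrand depend on the gradient only through its modulus:
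\begin{equation}\label{fun}
\mathcal F(w;\Omega):=\int_{\Omega}A(x,|Dw|)\dx,\qquad w\colon\Omega\subset\R^{n}\to\R^{N},\quad n\ge2.
\end{equation}
This restores the second layer in great generality. We refer to \cite{tol83,dsv09,ok26} for autonomous integrands. De Filippis, De Filippis \& H\"ast\"o \cite{ddh26} recently proved vectorial Schauder estimates for \eqref{fun} down to nearly linear growth, with H\"older dependence on $x$.

Much less is known about the first layer. The basic model is
\begin{equation}\label{model}
w\mapsto\int_{\Omega}\cc(x)|Dw|^{p}\dx,\qquad \cc\ \mbox{measurable},\quad \Lambda^{-1}\le\cc\le\Lambda,\quad 1<p<\infty.
\end{equation}
For $p=2$ the components decouple, and De Giorgi's theorem applies to each of them. For $p\ne2$ they solve one and the same linear equation, but its coefficient $\cc|Du|^{p-2}$ is neither bounded above nor below. Local boundedness of minimizers goes back to Meier \cite{mei82}. Behn, Diening, Nowak \& Scharle \cite{bdns25} revisited it and raised the question of H\"older continuity, which Ok \cite{ok26} has since answered for autonomous integrands. To our knowledge, it has remained undecided whether minimizers of \eqref{model} are continuous. We show that the answer depends on $p$, and that radial structure stops being sufficient when the growth is close to linear.

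\begin{definition}
A map $u\in W^{1,p}_{\rm loc}(\Omega,\R^{N})$ is a local minimizer of $\mathcal F$ if $\mathcal F(u;B)\le\mathcal F(w;B)$ for all balls $B\Subset\Omega$ and all $w\in u+W^{1,p}_{0}(B,\R^{N})$.
\end{definition}

\begin{theorem}\label{t1}
Let $n,N\ge2$ and $1<p\le2$. All local minimizers of all functionals \eqref{model} are continuous if and only if
$$p\ge 2-\frac2n.$$
\end{theorem}

This follows from the next two theorems, which also treat superquadratic growth. The first allows for general radial integrands, and its range of exponents does not depend on the ellipticity constant.

\begin{theorem}\label{t2}
Let $u$ be a local minimizer of \eqref{fun} under assumption \eqref{ass}, with $p>1$ and
\begin{equation}\label{range}
(n-1)|p-2|\le p.
\end{equation}
There are $\gamma\in(0,1)$ and $c\ge1$, depending only on $n,N,p,\Lambda$, such that
$$
[u]_{0,\gamma;B_{r/2}}\le\frac{c}{r^{\gamma+n/p}}\inf_{\xi\in\R^{N}}\|u-\xi\|_{L^{p}(B_{r})}\qquad\mbox{for every ball } B_{r}\Subset\Omega.
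$$
\end{theorem}

\begin{theorem}\label{t3}
Assume that either
\begin{equation}\label{bad}
n\ge3,\quad 1<p<2-\frac2n,\qquad\mbox{or}\qquad n\ge6,\quad\frac{4(n-2)}{n-3}<p<n.
\end{equation}
There is a functional \eqref{model} on $\R^{n}$ with a bounded local minimizer $u\colon\R^{n}\to\R^{2}$ that is discontinuous at the origin. More precisely, $u$ is locally Lipschitz in $\R^{n}\setminus\{0\}$ with $|Du(x)|\le c/|x|$, and on every sphere centered at the origin it takes the value $0$ and all values of modulus one.
\end{theorem}

The same map disproves the Liouville theorem. In dimension three the picture is complete, since $p>3$ is covered by Sobolev embedding: De Giorgi's theorem holds exactly when $p\ge4/3$. Every $p\in(1,2)\cup(4,\infty)$ has a counterexample in some dimension. In particular, the scalar H\"older theory under generalized growth \cite{hht17} does not extend to radial systems. We leave undecided the exponents $p<n$ with $2(n-1)/(n-2)<p\le4(n-2)/(n-3)$, which occur only if $n\ge4$.

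Let us describe the proofs. For Theorem \ref{t2} we shrink the convex hull of the range of $u$, a classical strategy for diagonal systems, cf.\ \cite{caf82}. A cap of the hull with height-to-width ratio $\theta$ can be removed if its preimage has measure at most $c\theta^{(n-1)|p-2|/p}$. The factor $n-1$ comes from the choice of cut-off functions introduced by Bella \& Sch\"affner \cite{bs21}. Differentiation with respect to the Gauss curvature measure of the hull then provides caps whose preimage has measure $O(\theta)$. Comparing the two powers gives \eqref{range}.

In Theorem \ref{t3}, $|u|$ attains its maximum on a fractal cone. There $Du$ vanishes while $u$ runs through a circle, as in Whitney's example \cite{whi35}. We first find $u$ explicitly for a singular metric with rotational symmetry. We then flatten the metric by snowflake maps of the kind used in \cite{dt99,rv17}, which we construct directly because we need them to depend on parameters. Finally, we make the coefficients scalar by inserting the neutral coated ellipsoids of homogenization theory \cite[Chapter 7]{mil02}.

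\subsubsection*{Outline of the paper} Section \ref{pre} fixes the notation and collects standard tools. Section \ref{hol} proves Theorem \ref{t2}. Section \ref{snow} constructs the snowflake maps, and Section \ref{mat} uses them to obtain a discontinuous solution with matrix coefficients. Section \ref{sca} completes the proofs of Theorems \ref{t3} and \ref{t1}.

\section{Preliminaries}\label{pre}

\subsection{Notation}
The symbols $\lesssim$, $\approx$ denote inequalities up to constants depending only on the fixed parameters. For symmetric matrices and metrics they are meant in the sense of forms. We write $\T=\R/\Z$. A map is \emph{tame} if it is smooth on an open set of full measure. Semialgebraic maps are tame. Tameness is preserved by inverting, or precomposing with, a tame locally bi-Lipschitz homeomorphism.

\subsection{Structural assumptions}
In Theorem \ref{t2}, $A$ is measurable in $x$ and $C^{1}$ in $t$, with $A(x,0)=0$ and
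\begin{equation}\label{ass}
\Lambda^{-1}t^{p-1}\le\partial_{t}A(x,t)\le\Lambda t^{p-1}.
\end{equation}
Local minimizers then satisfy
\begin{equation}\label{el}
\diver(a\,Du)=0,\qquad \Lambda^{-1}|Du|^{p-2}\le a\le\Lambda|Du|^{p-2}\ \mbox{ on }\{Du\ne0\},
\end{equation}
where we set $a=0$ on $\{Du=0\}$. We call $u\in W^{1,p}_{\rm loc}$ a \emph{solution} if \eqref{el} holds weakly for some measurable $a$. This class is invariant under translations and dilations of the domain and of the target. Solutions satisfy the usual Caccioppoli inequality and
\begin{equation}\label{sup}
\|u-\xi\|_{L^{\infty}(B_{r/2})}\lesssim r^{-n/p}\|u-\xi\|_{L^{p}(B_{r})},
\end{equation}
cf.\ \cite{mei82,bdns25}. Indeed, for $\xi=0$, testing with $\eta^{p}(1-k/|u|)_{+}u$ gives
$$\int(1-k/|u|)_{+}\eta^{p}|Du|^{p}\dx\lesssim\int_{\{|u|>k\}}|u|^{p}|D\eta|^{p}\dx,$$
to which De Giorgi's iteration applies.

\subsection{Standard tools}\label{tools}
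(T1) Let $d=n-1$ and fix $q>p$ with $\vartheta:=1/d-1/p+1/q>0$. The inequalities of Sobolev and H\"older give, for $1/2\le r\le1$,
$$\|f\|_{L^{q}(\partial B_{r})}\lesssim\mathcal H^{d}(\{f\ne0\})^{\vartheta}\|f\|_{W^{1,p}(\partial B_{r})}.$$

(T2) Let $\mu,\nu$ be Radon measures on $\R^{N}$. For $\mu$-a.e.\ $z$, the ratio $\nu(\bar B_{\delta}(z))/\mu(\bar B_{\delta}(z))$ has a finite limit as $\delta\to0$, and the limit is zero if $\nu\perp\mu$ \cite[Chapter 2]{mat95}. Taking Lebesgue measure for $\nu$ gives $\mu(\bar B_{\delta}(z))\ge c_{z}\delta^{N}$ for small $\delta$. Hence $\mu(\bar B_{3\delta}(z))\le4^{N}\mu(\bar B_{\delta}(z))$ along a sequence $\delta\to0$.

(T3) On an annulus $\mathcal R$, every $f\in C^{\infty}_{c}(\mathcal R)$ with zero integral is the divergence of a field $X\in C^{\infty}_{c}(\mathcal R,\R^{n})$ that depends linearly on $f$, with $\|X\|_{W^{j+1,2}}\le c_{j}\|f\|_{W^{j,2}}$ for all $j$ \cite[Section III.3]{gal11}.

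(T4) Let $f$ be a bi-Lipschitz homeomorphism that is the identity outside a box centered at $0$. Alexander's trick $f^{\tau}(x):=\tau f(x/\tau)$, $f^{0}:={\rm id}$, joins $f$ to the identity. The map $(\tau,x)\mapsto(\tau,f^{\tau}(x))$ is bi-Lipschitz for $\tau\in[0,1]$, and semialgebraic if $f$ is.

\section{H\"older estimates}\label{hol}

\subsection{Removing a cap}
Let $u$ be a bounded solution in $B_{2}$ and let $f=u\cdot e-\tau$, with $|e|=1$ and $\tau\in\R$. In this subsection we assume that, for some $z\in\R^{N}$ and $\sd\ge1$,
\begin{equation}\label{cap}
f\le1\ \mbox{ in }B_{2},\qquad|u-z|\le\sd\ \mbox{ on }\{f>0\}.
\end{equation}
We set $Q:=\sd^{|p-2|/p}$. Constants are independent of $\sd$.

\begin{lemma}\label{cacc}
Let $k\ge0$ and $v=(f-k)_{+}$. Let $0\le\eta\le1$ be Lipschitz with compact support in $B_{2}$, and let $E$ be measurable. Then
$$
\int\eta^{p}|Dv^{2}|^{p}\dx\lesssim Q^{p}Z,\qquad Z:=\int_{\{v>0\}\setminus E}|D\eta|^{p}\dx+\int_{E}|Du|^{p-1}|D\eta|\dx.
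$$
\end{lemma}

\begin{proof}
Put $X=\int\eta^{p}a|Dv|^{2}\dx$ and $Y=\int\eta^{p}v^{2}|Du|^{p}\dx$, and recall that $v\le1$. Testing \eqref{el} with $\eta^{p}v^{2}(u-z)$ gives $Y\lesssim\sd(XY)^{1/2}+\sd Y^{1-1/p}Z^{1/p}+\sd Z$. Therefore
\begin{equation}\label{Y}
Y\lesssim\sd^{2}X+\sd^{p}Z.
\end{equation}
Testing with $\eta^{p}ve$ gives $X\le p\int\eta^{p-1}va|Dv||D\eta|\dx$. The part of this integral over $E$ is at most $cZ$.

If $p\ge2$, the inequalities of Young and H\"older yield $X\lesssim Y^{1-2/p}Z^{2/p}+Z$. By \eqref{Y}, $Y\lesssim\sd^{p}Z$, and so $X\lesssim\sd^{p-2}Z$. We conclude using $|Dv|^{p}\lesssim a|Dv|^{2}$.

If $p<2$, then $a|Dv|\lesssim(a|Dv|^{2})^{1-1/p}$. Hence $X\lesssim Z$, and $Y\lesssim\sd^{2}Z$ by \eqref{Y}. Moreover,
$$
|Dv^{2}|^{p}\lesssim v^{2-p}|Dv|^{p}\approx(a|Dv|^{2})^{p/2}(v^{2}|Du|^{p})^{1-p/2}.
$$
The integral to be estimated is thus at most $cX^{p/2}Y^{1-p/2}\lesssim\sd^{2-p}Z$.
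\end{proof}

\begin{lemma}\label{clear}
Let $d=n-1$. For every $L\ge1$ there is $\eps\equiv\eps(n,N,p,\Lambda,L)>0$ such that
$$
|\{f\le0\}\cap B_{1/2}|\ge\frac1L,\qquad|\{f>0\}\cap B_{1}|\le LQ^{-d},\qquad\int_{B_{1}}|D(f_{+})^{2}|^{p}\dx\le\eps Q^{p-d}
$$
together imply $f\le1/2$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
For $j\ge0$ put $r_{j}=1/2+2^{-j-1}$, $v_{j}=(f-1/2+2^{-j-1})_{+}$ and
$$\int_{B_{r_{j}}}|Dv_{j}^{2}|^{p}\dx=:Q^{p-d}y_{j}.$$
Below, $C$ depends on $n,N,p,\Lambda,L$. By the first assumption and Poincar\'e's inequality, $\|v_{j}^{2}\|^{p}_{W^{1,p}(B_{r_{j}})}\le CQ^{p-d}y_{j}$. Hence, on a set $I$ occupying at least half of $(r_{j+1},r_{j})$,
$$
\mathcal H^{d}(\{v_{j}>0\}\cap\partial B_{r})\le C2^{j}Q^{-d},\qquad\|v_{j}^{2}\|^{p}_{W^{1,p}(\partial B_{r})}\le C2^{j}Q^{p-d}y_{j}.
$$
We have $v_{j}\ge2^{-j-2}$ on $\{v_{j+1}>0\}$. So (T1) gives, for $r\in I$,
$$
\mathcal H^{d}(\{v_{j+1}>0\}\cap\partial B_{r})\le C^{j+1}Q^{-d\vartheta q}(Q^{p-d}y_{j})^{q/p}=C^{j+1}Q^{-d}y_{j}^{q/p}.
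$$
Apply Lemma \ref{cacc} to $v_{j+1}$, with $E=\emptyset$ and the radial cut-off function satisfying $-\eta'=\mathbf 1_{I}/|I|$. We obtain $y_{j+1}\le C^{j+1}y_{j}^{q/p}$. Since $q>p$ and $y_{0}\le\eps$, for small $\eps$ we have $y_{j}\to0$. Thus $(f-1/2)_{+}=0$ in $B_{1/2}$.
\end{proof}

\subsection{Caps of convex sets}
Let $K\subset\R^{N}$ be compact and convex, with support function $H$. At a.e.\ $e$, the gradient $DH(e)$ exists and is the unique maximizer of $\zeta\cdot e$ on $K$. We use the curvature measure
$$\mu(S):=|\{e\in\R^{N}:|e|\le1,\ DH(e)\in S\}|.$$

\begin{lemma}\label{geo}
There is $c_{1}\equiv c_{1}(N)>0$ with the following property. If $\theta:=\mu(\bar B_{\delta}(z))>0$ and $K\cap\partial B_{3\delta}(z)\ne\emptyset$, then for some unit vector $e$
$$\{\zeta\in K:\zeta\cdot e\ge H(e)-c_{1}\delta\theta\}\subset B_{3\delta}(z).$$
\end{lemma}

\begin{proof}
Assume $z=0$ and $\delta=1$. Let $H_{1},H_{2}$ be the support functions of $K\cap\bar B_{1}$ and $K\cap\partial B_{3}$. Put $G=H_{1}-H_{2}$ and $t=\max_{|e|\le1}G$. Then $|DG|\ge2$ a.e., and $G(e)>0$ whenever $DH(e)\in\bar B_{1}$. Both $H_{i}$ are convex and $3$-Lipschitz, so the measure $\Delta G$ has mass at most $c(N)$ in $B_{2}$. With a cut-off function $\mathbf 1_{B_{1}}\le\eta\le\mathbf 1_{B_{2}}$,
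$$
4\theta\le\int\eta|DG_{+}|^{2}=-\int\eta G_{+}\,{\rm d}\Delta G-\int G_{+}D\eta\cdot DG\le c(N)t.
$$
Choose a unit vector $e$ with $G(e)=t$. The convex set $\{\zeta\in K:\zeta\cdot e>H_{2}(e)\}$ meets $\bar B_{1}$ and misses $\partial B_{3}$, so it lies in $B_{3}$. It contains every $\zeta\in K$ with $\zeta\cdot e\ge H(e)-t/2$.
\end{proof}

Let $\mathcal E_{R}$ be the set of points of $K$ lying on the boundary of a closed ball of radius $R$ that contains $K$. Put $\mathcal E=\bigcup_{R\in\mathbb N}\mathcal E_{R}$. Then
\begin{equation}\label{conc}
\mu(\R^{N}\setminus\mathcal E)=0.
\end{equation}
Indeed, by Alexandrov's theorem, for a.e.\ unit vector $e$ there is $R\in\mathbb N$ such that $z=DH(e)$ satisfies
$$H(e')\le z\cdot e'+\tfrac R2|e'-e|^{2}=(z-Re)\cdot e'+R\qquad\mbox{for all unit vectors }e'.$$
This says that $K\subset\bar B_{R}(z-Re)$.

\subsection{Proof of Theorem \ref{t2}}
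Let $K(u;B)$ be the closed convex hull of the essential range of $u$ on $B$. Let $W(K)$ be the mean width of $K$. It is continuous, strictly increasing under inclusion, and comparable to the diameter. By \eqref{sup} and scaling, it suffices to find $\eps_{0}\equiv\eps_{0}(n,N,p,\Lambda)>0$ such that every bounded solution in $B_{2}$ satisfies
\begin{equation}\label{decay}
W(K(u;B_{1/2}))\le(1-\eps_{0})W(K(u;B_{2})).
\end{equation}

\subsubsection*{Step 1: compactness}
Suppose that no such $\eps_{0}$ exists. After normalizing and passing to a subsequence, we find uniformly bounded solutions $u_{j}$, with coefficients $a_{j}$, such that $K(u_{j};B_{2})$ and $K(u_{j};B_{1/2})$ converge in Hausdorff distance to the same convex set $K$ of diameter one. We may assume that $u_{j}\to u$ a.e.\ and weakly in $W^{1,p}(B_{7/4})$. Define $H,\mu,\mathcal E$ from $K$, and put
$$
E:=B_{3/2}\cap u^{-1}(\mathcal E),\qquad m(S):=|B_{3/2}\cap u^{-1}(S)|,\qquad m'(S):=m(S\setminus\mathcal E).
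$$

\subsubsection*{Step 2: vanishing of the gradients on $E$}
We claim that
\begin{equation}\label{van}
\int_{E}|Du_{j}|^{p-1}\dx\to0.
\end{equation}
Fix $R\ge2$ and let $F(\zeta)=\max\{|\zeta-\xi|^{2}-R^{2}:K\subset\bar B_{R}(\xi)\}$. Then $F-|\zeta|^{2}$ is convex, $F\le0$ on $K$, and $F=0$ on $\mathcal E_{R}$. Given $h\in(0,1)$, let $\tilde F$ be a mollification of $F$ with $|\tilde F-F|\le h/4$ near $K$. For large $j$ we have $v_{j}:=(\tilde F(u_{j})+h)_{+}\le2h$.

Test \eqref{el} with $\eta^{2}v_{j}D\tilde F(u_{j})$, where $\mathbf 1_{B_{3/2}}\le\eta\le\mathbf 1_{B_{7/4}}$. As $D^{2}\tilde F\ge2\mathrm I$,
$$
\int\eta^{2}a_{j}\big(|Dv_{j}|^{2}+2v_{j}|Du_{j}|^{2}\big)\dx\le2\int\eta v_{j}a_{j}|Dv_{j}||D\eta|\dx.
$$
We now absorb the right-hand side. For $p\ge2$ we use that $a_{j}$ is bounded in $L^{1}(B_{7/4})$. For $p<2$ we use $a_{j}|Dv_{j}|\le c_{R}(a_{j}|Dv_{j}|^{2})^{1-1/p}$. The result is
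$$\int_{B_{3/2}\cap\{v_{j}\ge h/2\}}|Du_{j}|^{p}\dx\le c_{R}h^{\min\{1,p-1\}}.$$
Almost every point of $u^{-1}(\mathcal E_{R})$ belongs to $\{v_{j}\ge h/2\}$ for all large $j$. Since $h$ and $R$ are arbitrary, $Du_{j}\to0$ in measure on $E$. The bound in $L^{p}$ gives \eqref{van}.

\subsubsection*{Step 3: choice of a cap}
By \eqref{conc}, $m'\perp\mu$. Moreover, $\mu$ is not a Dirac mass, because $K$ is not a point. So (T2) provides $z\in K$ such that $u$ is not a.e.\ equal to $z$ in $B_{1/2}$, and a sequence $\delta\to0$ along which $\theta:=\mu(\bar B_{\delta}(z))>0$ satisfies
\begin{equation}\label{dens}
m(\bar B_{3\delta}(z))\le C_{z}\theta,\qquad m'(\bar B_{3\delta}(z))=o(1)\,\theta.
\end{equation}
For small $\delta$ in this sequence, take $e$ from Lemma \ref{geo} and put
$$
h=c_{1}\delta\theta,\qquad\tilde u_{j}=\frac{2u_{j}}{3h},\qquad f_{j}=\frac{2}{3h}\big(u_{j}\cdot e-H(e)+h\big),\qquad\sd=\frac{2}{c_{1}\theta}.
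$$
Decreasing $c_{1}$, we have $\sd\ge1$. For large $j$, the function $f_{j}$ is at most one, and $|u_{j}-z|<3\delta$ on $\{f_{j}>0\}$. Thus $\tilde u_{j}$ and $f_{j}$ satisfy \eqref{cap}.

\subsubsection*{Step 4: conclusion}
Assumption \eqref{range} gives $Q^{d}\le\sd$, that is, $\theta\lesssim Q^{-d}$. By \eqref{dens} and the choice of $z$, the first two hypotheses of Lemma \ref{clear} hold for large $j$, with $L$ independent of small $\delta$. By Lemma \ref{cacc}, \eqref{van} and \eqref{dens},
$$
\limsup_{j\to\infty}\int_{B_{1}}|D(f_{j})_{+}^{2}|^{p}\dx\lesssim Q^{p}m'(\bar B_{3\delta}(z))=o(1)\,Q^{p-d}.
$$
Fix $\delta$ so small that the third hypothesis also holds for large $j$. Then $f_{j}\le1/2$ in $B_{1/2}$. However, $K(u_{j};B_{1/2})\to K$ implies that the essential supremum of $f_{j}$ on $B_{1/2}$ tends to $2/3$. This contradiction proves \eqref{decay}. \qed

\section{Snowflake maps}\label{snow}

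In this section points are written $x=(s,y)\in\R\times\R^{k}$, with $k\ge1$, and $|y|$ is the maximum norm. We put
$$T=\{|y|\le1\},\qquad\mathcal G=\{3|y|\le\dist(s,\Z)\}.$$

\begin{lemma}\label{gen}
For every small $\lambda$ with $1/\lambda\in300\mathbb N$, there are an integer $M$, a number $L=\lambda M$ with $c(k)^{-1}\le L\lambda^{k}<1$, and maps $h^{\tau}$, $0\le\tau\le1$, with the following properties.
\begin{itemize}
\item[(a)] The map $(\tau,x)\mapsto(\tau,h^{\tau}(x))$ is a bi-Lipschitz, locally semialgebraic homeomorphism, and $h^{0}={\rm id}$. Each $h^{\tau}$ commutes with $s\mapsto s+1$, preserves the slab $\{0\le s\le1\}$, and is the identity outside $T$.
\item[(b)] The map $h:=h^{1}$ sends $T/M$ into $T$. For a.e.\ $x\in T/M$, at least one of the statements ``$Dh(x)/L$ is orthogonal'' and ``$h(x)\in\mathcal G$'' holds. Both hold if $Mx\in\mathcal G$.
\end{itemize}
\end{lemma}

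\begin{proof}
\emph{A detour.} In the rectangle $[0,30\lambda]\times[-1/20,1/20]$ consider the polygonal arc with successive vertices
$$(0,0),\quad(10\lambda,0),\quad(10\lambda,\tfrac1{25}),\quad(20\lambda,\tfrac1{25}),\quad(20\lambda,0),\quad(30\lambda,0).$$
Let $\ell$ be its length. We call its two vertical edges \emph{long}. The strip of half-width $\lambda$ around the arc, with mitred corners, is the image of $[0,\ell]\times[-\lambda,\lambda]$ under a piecewise linear embedding $P_{0}(\sigma,v)$. We take $P_{0}(\cdot,0)$ to be the arclength parametrization, and $P_{0}$ to be locally isometric outside the wedges $\{|\sigma-\sigma_{c}|\le2|v|\}$ at the four corners $\sigma_{c}$.

Apply the piecewise linear Schoenflies theorem to the two complementary polygons. It extends $(\sigma,v)\mapsto P_{0}(\ell\sigma/(30\lambda),v)$ to a piecewise linear homeomorphism of the rectangle that is the identity on the boundary. By (T4) we extend it to $k-1$ further variables $y'$, so that it is independent of $y'$ for $|y'|\le\lambda$ and is the identity for $|y'|\ge2\lambda$.

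\emph{Iterated detours.} Start from the straight tube $[0,1]\times[-\lambda,\lambda]^{k}$. At stage $1$, perform consecutive detours in the direction $y_{1}$ along $1/3\le s\le2/3$. At stage $i=2,\dots,k$, perform as many consecutive detours as possible in the direction $y_{i}$ along each long edge created at stage $i-1$, staying at distance $10\lambda$ from its ends. Keep all vertices in $\lambda\Z^{1+k}$.

Before stage $i$ the arc lies in $\{y_{i}=\dots=y_{k}=0\}$, and the segments to be modified are at distance at least $10\lambda$ from all other edges. So the moves of one stage have nonoverlapping supports, and each meets the tube only in the straight piece that it replaces. Each stage multiplies the number of long edges by a factor between $1/(c\lambda)$ and $1/(10\lambda)$. The final length $L\in\lambda\mathbb N$ therefore satisfies the stated bounds.

Composing the moves gives a semialgebraic bi-Lipschitz homeomorphism $f$ of $[0,1]\times[-1,1]^{k}$ that is the identity on the boundary. There is an increasing piecewise linear homeomorphism $\phi$ of $[0,1]$ such that
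$$f(\phi(s),y)=P(Ls,y)\qquad\mbox{for }|y|\le\lambda,$$
where $P$ parametrizes the final tube. The map $P$ is locally isometric outside wedges $\{|\sigma-\sigma_{c}|\le2|y|\}$, with $\sigma_{c}\in\lambda\Z$.

\emph{The map $h$.} Let $f_{1}$ equal $(\phi(s),Ly)$ for $|y|\le1/M$, and the identity for $|y|\ge1$. We obtain it by composing a piecewise linear radial stretch in $y$ with a map $((1-\eta(|y|))s+\eta(|y|)\phi(s),y)$, where $\eta$ is a piecewise linear cut-off. Both factors are joined to the identity by linear interpolation, and $f$ is joined to it by (T4). Extending periodically, $h=f\circ f_{1}$ satisfies (a).

On $T/M$ and for $0\le s\le1$, we have $h(x)=P(Lx)$. If $Mx\in\mathcal G$, then $Lx$ is outside the wedges. The modified part of the tube, which contains all the corners, lies in $\{1/4\le s\le3/4,\ |y|\le1/12\}\subset\mathcal G$. On the two remaining straight ends, $h$ is the dilation by $L$ about $(0,0)$ or $(1,0)$, which maps the relevant part of $\mathcal G/M$ into $\mathcal G$. This proves (b).
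\end{proof}

\begin{proposition}\label{flake}
There are exponents $\alpha<k/(k+1)$, arbitrarily close to $k/(k+1)$, for which one has homeomorphisms $H=H_{r_{0},r_{1}}$ of $\T\times\R^{k}$, with $0<r_{0}\le1$ and $0\le r_{1}\le r_{0}$, satisfying the following.
\begin{itemize}
\item[(i)] $H$ is the identity on $\{|y|\ge r_{0}\}$, and everywhere if $r_{1}=r_{0}$. Moreover, $\dist(H(x),x)\lesssim r_{0}$.
\item[(ii)] $H$ is tame and locally bi-Lipschitz where $|y|+r_{1}>0$, and there
$$|DH\,\xi|\approx\Big(1+\frac{r_{0}}{|y|+r_{1}}\Big)^{\alpha}|\xi|\qquad\mbox{for all }\xi\in\R^{1+k}.$$
\item[(iii)] For $r_{1}>0$, $H$ is locally Lipschitz and locally semialgebraic as a function of $(\log r_{0},\log r_{1},x)$, and $|r_{0}\partial_{r_{0}}H|+|r_{1}\partial_{r_{1}}H|\lesssim r_{0}$.
\item[(iv)] For $r_{1}=0$, $H^{-1}$ is Lipschitz and $H(\{y=0\})$ has measure zero.
\end{itemize}
\end{proposition}

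\begin{proof}
Define $\alpha$ by $L=M^{\alpha}$. By Lemma \ref{gen}, $\alpha<k/(k+1)$, and $\alpha\to k/(k+1)$ as $\lambda\to0$. Put $h^{\tau}_{l}(x)=M^{-l}h^{\tau}(M^{l}x)$ and $h_{l}=h_{l}^{1}$.

For a.e.\ $x\in T/M^{j+1}$, the derivative of $h_{i}\circ\dots\circ h_{j}$ is the product of the matrices $Dh(x_{l+1}/M)$, $i\le l\le j$. Here $x_{j+1}=M^{j+1}x$ and $x_{l}=h(x_{l+1}/M)\in T$. If one factor is not $L$ times an orthogonal matrix, then the next point of the orbit lies in $\mathcal G$ by (b), and so do all later ones. Hence at most one factor is exceptional, and
\begin{equation}\label{prod}
|D(h_{i}\circ\dots\circ h_{j})(x)\xi|\approx L^{j-i+1}|\xi|
\end{equation}
with constants independent of $i,j$.

For $r_{1}>0$ define $H=h_{1}^{\tau_{1}}\circ h_{2}^{\tau_{2}}\circ\cdots$, where
$$\tau_{l}=\big(\min\{1,\ l+\log_{M}r_{0},\ -l-\log_{M}r_{1}\}\big)_{+}.$$
The nontrivial factors have $r_{1}<M^{-l}<r_{0}$, say $i\le l\le j$, and $\tau_{l}=1$ for $i<l<j$. They preserve the slabs of width $M^{-i}$, which gives (i).

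If $M^{-l-1}<|y|\le M^{-l}$, the factors with index above $l$ do not move $x$. The first and last of the remaining factors have bounded distortion, and \eqref{prod} applies to those in between. This gives (ii). It follows that $|\partial_{\tau_{l}}H|\lesssim L^{l-i}M^{-l}\le M^{-i}$. Only the two extreme parameters can vary locally, whence (iii).

As $r_{1}\to0$, the maps converge uniformly because $L<M$, and their inverses are uniformly Lipschitz by (ii). The limit $H_{r_{0},0}$ agrees with $H_{r_{0},r_{1}}$ outside $\{|y|\le Mr_{1}\}$. The image of this tube has measure $O(r_{1}^{k-\alpha(k+1)})$, which proves (iv).
\end{proof}

\section{A discontinuous solution with matrix coefficients}\label{mat}

From now on \eqref{bad} is in force. We identify the target $\R^{2}$ with $\mathbb C$.

\begin{proposition}\label{matp}
There are a bounded map $u\in W^{1,p}_{\rm loc}(\R^{n},\R^{2})$ and a symmetric matrix field $\sA\approx|Du|^{p-2}\mathrm I$ such that $\diver(\sA Du^{i})=0$ weakly in $\R^{n}$ for $i=1,2$. They have the following properties.
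\begin{itemize}
\item $u$ is locally Lipschitz in $\R^{n}\setminus\{0\}$, with $|Du|\lesssim1/|x|$.
\item $u$ and $\sA$ are smooth, and $Du$ has rank two, on an open set $U$ of full measure.
\item On every sphere centered at the origin, $u$ takes the value $0$ and all values of modulus one at points outside $U$.
\end{itemize}
\end{proposition}

\subsubsection*{Step 1: exponents}
Put $k=n-2$ and $\kappa=n-p>0$. Take an exponent $\alpha<k/(k+1)$ from Proposition \ref{flake}. Take an exponent $\beta<1/2$ from the same proposition with $k=1$. Define
$$
(\gamma,\nu):=\begin{cases}(\beta(4-p),\,2)&\mbox{if }p<2,\\(\beta(p-2),\,2\alpha)&\mbox{if }p>4,\end{cases}\qquad\quad\sigma:=\frac{2(1-\alpha)}{\gamma-1}.
$$
We choose $\alpha,\beta$ so close to their upper bounds that $\gamma>1$ and
\begin{equation}\label{num}
\alpha+\beta\sigma\le2\quad\mbox{if }p<2,\qquad\qquad\gamma\sigma\le1\quad\mbox{if }p>4.
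\end{equation}
This is possible because, in the limit, \eqref{num} becomes
$$\frac{2}{2-p}\le n,\qquad\mbox{respectively}\qquad\frac{2(p-2)}{p-4}\le n-1,$$
and these hold strictly by \eqref{bad}. For $p>4$, \eqref{num} gives $2(1-\alpha)<1$ and $\beta\sigma\le1/(p-2)$, so $\beta\sigma<1/2<\alpha$. In both cases, therefore,
\begin{equation}\label{num2}
\alpha+\beta\sigma\le\nu.
\end{equation}

\subsubsection*{Step 2: coordinates}
Let $\eps\in(0,1)$ be small, to be fixed in Step 3. On $\mathcal M=\R^{2}\times\T\times\mathbb S^{k-1}$, with coordinates $(t,\zeta,s,\omega)$, put
$$
\rr=e^{\zeta-\eps t},\qquad\chi=(\sin^{2}\pi\zeta+\rr^{2\sigma})^{1/2},\qquad\Theta=\rr^{-\alpha}\chi^{-\beta}.
$$
If $k=1$, then $\mathbb S^{0}$ consists of two points. Consider the metric
$$
g=\begin{cases}{\rm d}t^{2}+\Theta^{2}({\rm d}s^{2}+\rr^{2}{\rm d}\zeta^{2})+\rr^{2-2\alpha}{\rm d}\omega^{2}&\mbox{if }\rr\le1,\\ {\rm d}t^{2}+\rr^{-2}({\rm d}s^{2}+{\rm d}\zeta^{2})+{\rm d}\omega^{2}&\mbox{if }\rr>1.\end{cases}
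$$
We construct a tame, locally bi-Lipschitz homeomorphism $\Phi\colon\mathcal M\to\R^{n}\setminus(\Gamma\cup\Sigma)$, where $\Gamma,\Sigma$ are closed cones of measure zero, such that
\begin{equation}\label{pull}
|\Phi|=e^{t},\qquad\Phi^{*}({\rm d}x^{2})\approx e^{2t}g.
\end{equation}

Let $G=H_{k^{-1/2},0}$ be the map of $\T\times\R^{k}$ with exponent $\alpha$. Next we define a homeomorphism $E_{t}$ of $\T\times(0,\infty)$ from the planar maps with exponent $\beta$. For each $r=e^{j-\eps t}\le1$ with $j\in\Z$, set
$$
E_{t}(s,\rr)=(0,r)+H_{r/4,\,r^{1+\sigma}/4}(s,\rr-r)\qquad\mbox{if }|\rr-r|\le r/4.
$$
These strips are disjoint, and $E_{t}$ is the identity elsewhere. Write $(s',\rr')=E_{t}(s,\rr)$ and
$$
\Phi=e^{t}\,\iota\big(G(s',\rr'\omega)\big),\qquad\iota(s,y)=\frac{(e^{2\pi is},y)}{\sqrt{1+|y|^{2}}}\in\mathbb S^{n-1}\subset\mathbb C\times\R^{k}.
$$
Here $\Sigma=\{0\}\times\R^{k}$, and $\Gamma$ is the cone over $\iota(G(\{y=0\}))$.

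For $\rr\le2$, Proposition \ref{flake} gives
$$\rr'\approx\rr,\qquad|DE_{t}\,\xi|\approx\chi^{-\beta}|\xi|,\qquad|DG\,\xi|\approx\rr^{-\alpha}|\xi|.$$
For $\rr\ge2$ both maps are the identity. So, at fixed $t$, the round metric pulls back to a metric comparable to the $(\zeta,s,\omega)$-part of $g$.

At fixed $\zeta$, the quantity $v=\rr-r$ satisfies $\partial_{t}v=-\eps v$. By (ii) and (iii), the $t$-derivative of $(s',\rr')$ in a strip is at most $cr+c|v|(r/|v|)^{\beta}\lesssim r$. Hence $\partial_{t}(\Phi/|\Phi|)$ is bounded on all of $\mathcal M$, and \eqref{pull} follows. Tameness follows from (ii) and (iii).

\subsubsection*{Step 3: the reduced equation for $\rr\le1$}
We look for a solution of the form $R(t,\zeta)e^{2\pi is}$. We first construct $R$ and functions $J_{1},J_{2},S$ of $(t,\zeta)$ satisfying
\begin{equation}\label{red}
\partial_{t}J_{1}+\partial_{\zeta}J_{2}=S.
\end{equation}
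Summing over unit intervals in $\zeta$ gives, uniformly in $\eps$,
\begin{equation}\label{int}
\int_{-\infty}^{\zeta}\rr^{b}\chi^{-q}\,{\rm d}\zeta'\approx\rr^{b-\sigma(q-1)_{+}}\qquad\mbox{if }q\ne1\mbox{ and }b>\sigma(q-1)_{+}.
\end{equation}
Among the exponents $q=\beta(p-2),\beta(4-p),\beta(2-p)$, one equals $\gamma$ and the other two are below one. Recall that $\sigma(\gamma-1)=2(1-\alpha)$. Define
$$
R=R_{0}-w,\qquad w=\int_{-\infty}^{\zeta}\rr^{2}\chi^{\beta(2-p)}\,{\rm d}\zeta',
$$
with a large constant $R_{0}$. By \eqref{int}, $w\approx\rr^{\nu}$.

We have $\partial_{t}\log\rr=-\eps$ and $\partial_{t}\log\chi\in[-\eps\sigma,0]$. By \eqref{num}, the logarithmic $t$-derivative of the integrand in $w$ therefore lies between $-c\eps$ and $-\eps$. Thus
\begin{equation}\label{Rder}
R\approx1,\qquad R_{t}\approx\eps\rr^{\nu},\qquad R_{\zeta}=-\rr^{2}\chi^{\beta(2-p)}.
\end{equation}

Put $P=e^{\kappa t}\rr^{(1-\alpha)(k-1)}$ and, with a small constant $\delta>0$,
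$$
J_{1}=P\rr^{1+\nu}\Theta^{4-p},\qquad S=\delta P\rr\,\Theta^{2-p},\qquad J_{2}=\int_{-\infty}^{\zeta}(S-\partial_{t}J_{1})\,{\rm d}\zeta'.
$$
Since $\partial_{t}\log J_{1}=\kappa+O(\eps)$, we can fix $\eps$ so that $\partial_{t}J_{1}\approx J_{1}$. In both cases of \eqref{bad}, formula \eqref{int} gives
$$
\int_{-\infty}^{\zeta}J_{1}\,{\rm d}\zeta'\approx P\rr^{1+\alpha(p-2)}\approx\frac1\delta\int_{-\infty}^{\zeta}S\,{\rm d}\zeta'.
$$
For small $\delta$ we obtain $-J_{2}\approx P\rr^{1+\alpha(p-2)}$. In particular, $J_{2}\to0$ as $\zeta\to-\infty$. Comparing with \eqref{Rder},
\begin{equation}\label{in}
\frac{J_{1}}{R_{t}}\approx P\rr\,\Theta^{4-p},\qquad\frac{J_{2}}{R_{\zeta}}\approx P\rr^{-1}\Theta^{2-p},\qquad\frac SR\approx P\rr\,\Theta^{2-p}.
\end{equation}
Finally, $\rr^{\sigma}\le\chi\le\sqrt2$, \eqref{num} and \eqref{num2} yield $|R_{\zeta}|\lesssim\rr$ and $R_{t}\lesssim1/\Theta$. The derivative in $s$ therefore dominates, and
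\begin{equation}\label{grad}
|{\rm d}(Re^{2\pi is})|_{g}\approx1/\Theta\lesssim1.
\end{equation}

\subsubsection*{Step 4: the reduced equation for $\rr>1$}
Let $R^{*}(t),J_{1}^{*}(t),J_{2}^{*}(t)$ be the values on $\{\rr=1\}$ of the functions just defined. They are smooth and satisfy
$$(R^{*})'=O(\eps),\qquad J_{1}^{*}\approx-J_{2}^{*}\approx e^{\kappa t},\qquad(\log J_{1}^{*})'=\kappa+O(\eps).$$
The constant in the first estimate is independent of $R_{0}$. For $\rr>1$ put
$$
R=R^{*}/\rr,\qquad J_{1}=J_{1}^{*}/\rr^{3},\qquad J_{2}=J_{2}^{*}/\rr,\qquad S=\partial_{t}J_{1}-J_{2}.
$$
Since $J_{1},J_{2}$ are continuous across $\{\rr=1\}$, \eqref{red} holds weakly in the whole plane. If $R_{0}$ is large and $\eps$ is small, then $R_{t}\approx-R_{\zeta}=R\approx1/\rr$. Hence
\begin{equation}\label{out}
\frac{J_{1}}{R_{t}}\approx e^{\kappa t}\rr^{-2},\qquad\frac{J_{2}}{R_{\zeta}}\approx\frac SR\approx e^{\kappa t},\qquad|{\rm d}(Re^{2\pi is})|_{g}\approx1.
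\end{equation}

\subsubsection*{Step 5: back to $\R^{n}$}
By \eqref{red}, $\mathcal U=Re^{2\pi is}$ is a weak solution on $\mathcal M$ of
$$
\partial_{t}\Big(\frac{J_{1}}{R_{t}}\,\mathcal U_{t}\Big)+\partial_{\zeta}\Big(\frac{J_{2}}{R_{\zeta}}\,\mathcal U_{\zeta}\Big)+\partial_{s}\Big(\frac{S}{4\pi^{2}R}\,\mathcal U_{s}\Big)=0.
$$
By \eqref{in}--\eqref{out}, the three coefficients are comparable to the corresponding entries of the diagonal tensor
$$e^{\kappa t}|{\rm d}\mathcal U|_{g}^{p-2}\sqrt{\det g}\;g^{-1}.$$
We complete them with the $\omega$-block of this tensor, which does not affect $\mathcal U$. Put $u=\mathcal U\circ\Phi^{-1}$, and push the coefficients forward by $\Phi$. Since $\kappa=n-p$, \eqref{pull} gives a symmetric field $\sA\approx|Du|^{p-2}\mathrm I$ with $\diver(\sA Du^{i})=0$ outside $\Gamma\cup\Sigma$. Moreover, $|Du|\lesssim1/|x|$ there. The functions $R,J_{1},J_{2},S$ are smooth where $\rr\ne1$, and $R>0>R_{\zeta}$. This gives the set $U$, which we take disjoint from $\Gamma\cup\Sigma$.

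It remains to cross $\Gamma\cup\Sigma$. We use that a continuous function vanishing on a closed set, with bounded gradient elsewhere, is locally Lipschitz. This applies to $u$ near $\Sigma\setminus\{0\}$, after setting $u=0$ on $\Sigma$. Near $\Gamma\setminus\{0\}$ it applies to $u-u_{0}$, where
$$u_{0}(x)=R_{0}e^{2\pi is'},\qquad(s',y')=G^{-1}(\iota^{-1}(x/|x|)).$$
Indeed, $u_{0}$ is locally Lipschitz by (iv), while $w\to0$ and $\dist(s',s)\to0$ as $\rr\to0$. Thus $u$ is locally Lipschitz off the origin. On every sphere, it maps $\Gamma$ onto the circle of radius $R_{0}$.

Multiply a test function supported off the origin by a cut-off in $\zeta$. The resulting error in the weak formulation is controlled by $|J_{2}|$, which tends to zero as $\zeta\to\pm\infty$, locally uniformly in $t$. So the equation holds in $\R^{n}\setminus\{0\}$. Since $p<n$, we have $Du\in L^{p}_{\rm loc}$. A cut-off at $|x|=r$ produces an error $O(r^{n-p})$, so the equation holds in $\R^{n}$. Dividing $u$ by $R_{0}$ completes the proof of Proposition \ref{matp}. \qed

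\section{Scalar coefficients and proof of Theorem \ref{t3}}\label{sca}

We modify the pair $(u,\sA)$ inside $U$ in two stages. First we make $u$ piecewise affine and $\sA$ piecewise constant. Then we replace each constant matrix by a scalar coefficient.

\begin{lemma}\label{aff}
Let $u$ and the positive symmetric field $\sA$ be smooth near $x_{0}$, with $\diver(\sA Du^{i})=0$ for $i=1,2$ and $Du(x_{0})$ of rank two. For small $r$, the pair can be modified on a compact subset of $B_{2r}(x_{0})$ so that it keeps these properties, $u$ is affine and $\sA$ is constant in $B_{r}(x_{0})$. The changes in $Du$ and $\sA$ tend to zero uniformly as $r\to0$.
\end{lemma}

\begin{proof}
After rescaling to $B_{2}$ and subtracting a constant, $(u,\sA)$ converges smoothly as $r\to0$ to a linear map and a constant matrix. Use a fixed cut-off function to interpolate between this limit, near $\bar B_{1}$, and the rescaled pair, near $\partial B_{2}$. Call the result $(v,\hat\sA)$.

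Then $f^{i}=\diver(\hat\sA Dv^{i})$ has compact support in $\mathcal R=B_{2}\setminus\bar B_{1}$, and tends to zero smoothly. By symmetry of $\hat\sA$,
$$v^{2}f^{1}-v^{1}f^{2}=\diver(v^{2}\hat\sA Dv^{1}-v^{1}\hat\sA Dv^{2}).$$
The pair agrees with an exact solution near $\partial B_{2}$. The divergence theorem therefore gives $\int f^{i}=\int(v^{2}f^{1}-v^{1}f^{2})=0$.

By (T3), write $f^{i}=\diver X^{i}$. The function $X^{1}\cdot Dv^{2}-X^{2}\cdot Dv^{1}$ has zero integral, so it equals $\diver Z$, again by (T3). As $Dv^{1},Dv^{2}$ are independent, their orthogonal complements span $\R^{n}$. So there are antisymmetric matrix fields $\Omega^{i}$, depending smoothly on $Dv$ and linearly on $Z$, with $\Omega^{1}Dv^{2}-\Omega^{2}Dv^{1}=Z$. The fields $V^{i}_{b}=X^{i}_{b}-\sum_{a}\partial_{a}\Omega^{i}_{ab}$ satisfy
$$\diver V^{i}=f^{i},\qquad V^{1}\cdot Dv^{2}=V^{2}\cdot Dv^{1}.$$
Let $\xi_{1},\xi_{2}$ be the basis dual to $Dv^{1},Dv^{2}$ in their span. The matrix
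$$
\mathsf B=\sum_{i}(V^{i}\otimes\xi_{i}+\xi_{i}\otimes V^{i})-\sum_{i,j}(V^{i}\cdot Dv^{j})\,\xi_{i}\otimes\xi_{j}
$$
is symmetric, compactly supported in $\mathcal R$, and tends to zero uniformly. Since $\mathsf BDv^{i}=V^{i}$, the pair $(v,\hat\sA-\mathsf B)$ is the required modification.
\end{proof}

The next lemma is the coated ellipsoid construction \cite[Chapter 7]{mil02}. We include the proof because we need a lower bound on the gradient.

\begin{lemma}\label{ell}
Let $\sA_{0}$ be symmetric with $2\mathrm I\le\sA_{0}\le\Lambda_{0}\mathrm I$, and let $P\in\R^{2\times n}$. There are an ellipsoid $\mathcal O$, a function $a$ and a Lipschitz map $v$ with $v=Px$ outside $\mathcal O$, such that $a\approx1$ and $|Dv|\approx|P|$ in $\mathcal O$, and
$$\diver\big(\mathbf 1_{\mathcal O}(aDv-P\sA_{0})\big)=0\qquad\mbox{in }\R^{n}.$$
The constants depend only on $n,\Lambda_{0}$.
\end{lemma}

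\begin{proof}
Assume $\sA_{0}={\rm diag}(\lambda_{i})$, and put
$$
b=(n+1)\Lambda_{0},\qquad\theta_{0}=\frac{1+n/b}{1+\sum_{i}(\lambda_{i}-1)^{-1}},\qquad m_{i}=\frac{\theta_{0}}{\lambda_{i}-1}-\frac1b.
$$
Then $m_{i}>0$ and $\sum_{i}m_{i}=1-\theta_{0}<1$. With $\mathsf N={\rm diag}(m_{i})$ we have $\sA_{0}=\mathrm I+b\theta_{0}(\mathrm I+b\mathsf N)^{-1}$.

For $l_{1},\dots,l_{n}>0$ define
$$
\theta(\tau)=\prod_{i}(1+\tau/l_{i})^{-1/2},\qquad\mathsf m_{i}(\tau)=\frac12\int_{0}^{\tau}\frac{\theta(\tau')}{l_{i}+\tau'}\,{\rm d}\tau',
$$
so that $\sum_{i}\mathsf m_{i}=1-\theta$. In the variables $z_{i}=-\log l_{i}$, the vector $(\mathsf m_{i}(1))$ is the gradient of
$$F(z)=\int_{0}^{1}(1-\theta(\tau))\frac{{\rm d}\tau}{\tau}\ge\max\{0,z_{1},\dots,z_{n}\}-c.$$
The function $F(z)-\sum_{i}m_{i}z_{i}$ is coercive. At a minimum point we have $\mathsf m_{i}(1)=m_{i}$.

With these $l_{i}$, let $\mathcal O_{\tau}=\{\sum_{i}x_{i}^{2}/(l_{i}+\tau)<1\}$ and $\mathcal O=\mathcal O_{1}$. Define a Lipschitz field by
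$$
V=0\ \mbox{ in }\mathcal O_{0},\qquad V_{i}=\mathsf m_{i}(\tau)x_{i}\ \mbox{ on }\partial\mathcal O_{\tau},\ 0\le\tau\le1,\qquad V=\mathsf Nx\ \mbox{ outside }\mathcal O.
$$
In the shell $\mathcal O\setminus\mathcal O_{0}$ we have $DV={\rm diag}(\mathsf m_{i})+\theta\,\mathsf n\otimes\mathsf n$, where $\mathsf n$ is the unit normal to $\partial\mathcal O_{\tau}$. So $DV$ is symmetric and nonnegative everywhere, and has trace one in the shell.

Put $\tilde P=P(\mathrm I+b\mathsf N)^{-1}$ and $v=\tilde P(x+bV)$. Put $a=1+b$ in $\mathcal O_{0}$ and $a=1$ in the shell. Then $|Dv|\approx|P|$. The field
$$\tilde P\big[(1+b)\mathrm I+b(DV-(\tr DV)\mathrm I)\big]$$
is divergence free, because $DV$ is symmetric. It equals $aDv$ in $\mathcal O$, and $P\sA_{0}$ outside.
\end{proof}

\subsubsection*{Proof of Theorem \ref{t3}}
Let $(u_{0},\sA_{0})$ be the pair of Proposition \ref{matp}, with $\sA_{0}\ge\Lambda^{-1}|Du_{0}|^{p-2}\mathrm I$, and put $U_{0}=U$. At stage $l\ge0$, Vitali's theorem covers almost all of $U_{l}$ by disjoint balls $B_{2r}(x_{0})\Subset U_{l}$ on which Lemma \ref{aff} applies. We require $r\le2^{-l}|x_{0}|/10$, and that the modified pair satisfy
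$$
|Du_{l+1}-Du_{l}|\le2^{-l-3}|Du_{0}|,\qquad|\sA_{l+1}-\sA_{l}|\le2^{-l-3}\Lambda^{-1}|Du_{0}|^{p-2}.
$$
Let $U_{l+1}$ be the union of the open annuli $B_{2r}(x_{0})\setminus\bar B_{r}(x_{0})$.

Each stage leaves the fraction $1-2^{-n}$ of every ball untreated. The limit map $\bar u$ is therefore affine, and the limit matrix is constant, on each of countably many disjoint balls covering almost all of $U$. We have $|D\bar u|\approx|Du_{0}|$, and the matrix is comparable to $|D\bar u|^{p-2}\mathrm I$.

Now cover almost all of each of these balls by disjoint translated and dilated copies of the ellipsoid from Lemma \ref{ell}, applied to a suitable multiple of the constant matrix. Inserting the maps $v$, we obtain a map $u$ and a scalar function $a$ with
$$|Du|\approx|Du_{0}|\lesssim1/|x|,\qquad a\approx|Du|^{p-2}\qquad\mbox{a.e.}$$

Every modification changes the flux by a compactly supported divergence-free field. All the fluxes are bounded by $c|x|^{1-p}$, so the equation passes to the limit, and $\diver(aDu)=0$ in $\R^{n}$. The map $u$ is locally Lipschitz off the origin and coincides with $u_{0}$ outside $U$. It is bounded, since stage $l$ changes the map by at most $c2^{-l}$, and the last insertion changes it by at most $c$.

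Finally, $\cc:=a|Du|^{2-p}$ is measurable and bounded above and below by positive constants. The map $u$ solves the Euler--Lagrange system of \eqref{model}, so by convexity it is a local minimizer. \qed

\subsubsection*{Proof of Theorem \ref{t1}}
For $1<p\le2$, condition \eqref{range} reads $p\ge2-2/n$, and Theorem \ref{t2} gives continuity. If $1<p<2-2/n$, then $n\ge3$. The map of Theorem \ref{t3}, completed by $N-2$ zero components, is a discontinuous local minimizer. \qed

\end{document}
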